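\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\N{\mathcal N}
\def\L{\mathcal L}
\def\M{\mathcal M}
\def\U{\mathcal U}
\def\Y{\mathcal Y}
\def\A{\mathcal A}
\def\K{\mathcal K}
\def\ii{\mathrm i}
\def\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{exem}[theo]{Example}

\begin{document}

\title[Random walks in a cone of growing dimension]{A sine-kernel limit theorem for random walks in a cone of growing dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A random walk in $\RR^d$ with independent and identically distributed coordinates is conditioned to stay in the Weyl chamber for $n$ steps. For every bounded lattice step distribution, we prove that the coordinates converge, near each space-time point of the bulk, to the extended sine process of random matrix theory, provided that $d\to\infty$ and $d\le n/(\log n)^A$. This range of dimensions is optimal up to the logarithm.
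\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main result}
This paper determines, up to a power of $\log n$, how large the dimension of a Weyl chamber can be for a random walk conditioned to stay in it for $n$ steps to keep the local statistics of the Brownian meander. No determinantal structure and no log-concavity is assumed.

Let $\mu$ be a probability measure on $\RR$ with mean $0$ and variance $1$, whose support is a finite subset of an arithmetic progression. We write $h$ for its span. Let $S_1,\ldots,S_d$ be independent random walks with step distribution $\mu$, started at $0$ and linearly interpolated. The Weyl chamber and the exit time of $S=(S_1,\ldots,S_d)$ are
$$W=\{x\in\RR^d:x_1\ge\cdots\ge x_d\},\qquad T_W=\inf\{k\in\ZZ_{\ge1}:S(k)\notin W\}.$$
We study $S$ conditional on $\{T_W>n\}$.

In fixed dimension, a random walk conditioned to stay in a cone converges to the Brownian meander of the cone. This was proved by Bolthausen~\cite{Bol} for the half-line, by Garbit~\cite{Gar} for large classes of planar walks with bounded increments, and in general by Duraj and Wachtel~\cite{DuW}, building on~\cite{DW}. The meander of $W$ is the eigenvalue process of a Gaussian matrix~\cite{KT02}. So random matrix statistics appear if one lets first $n$, and then $d$, tend to infinity. The universality problem is to take the two limits together. It is difficult because the conditioning has probability less than $e^{-cd^2}$, while the coordinates must be located within a fraction of their spacing $\sqrt{n/d}$.

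Put $R(s)=\sqrt{2s(2-s)}$. At time $sn$ the coordinates should follow a semicircle law of radius $\sqrt{dn}\,R(s)$. For $s\in(0,1)$ and $q\in(-1,1)$, the corresponding position, density and velocity are
$$z=\sqrt{dn}\,R(s)q,\qquad \nu=\sqrt{\frac dn}\,\frac{2\sqrt{1-q^2}}{\pi R(s)},\qquad v=\sqrt{\frac dn}\,R'(s)q.$$
For $u\in\RR$, let $\Xi_n(u)$ be the point process formed by the $d$ points
$$\nu\big(S_i(sn+u/\nu^2)-z-vu/\nu^2\big),\qquad 1\le i\le d.$$
Let $p_t$ be the centered Gaussian density of variance $t$. The \emph{extended sine process} $(\Xi(u))_{u\in\RR}$ is the determinantal process with kernel
\begin{equation}\label{sine}
\frac1{2\pi}\int_{-\pi}^{\pi}e^{k^2(u'-u)/2+\ii k(x-x')}dk-\mathbf 1_{u>u'}\,p_{u-u'}(x-x')
\end{equation}
between $(u,x)$ and $(u',x')$. At a single time this is the sine kernel of the Gaussian unitary ensemble (GUE).

\begin{theo}\label{mainthm}
There is an absolute constant $A$ with the following property. Assume that $d\to\infty$ and $d\le n/(\log n)^A$. Then, for all $s\in(0,1)$, $q\in(-1,1)$ and $u_1<\cdots<u_k$, conditional on $\{T_W>n\}$,
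$$\big(\Xi_n(u_1),\ldots,\Xi_n(u_k)\big)\Rightarrow\big(\Xi(u_1),\ldots,\Xi(u_k)\big)$$
for the vague topology.
\end{theo}

There is no averaging over the time or the position. On the way we obtain the semicircle law down to polylogarithmic scales. Let $Q:[0,1]\to[-1,1]$ be defined by $\frac2\pi\int_{Q(u)}^1\sqrt{1-x^2}\,dx=u$, and put $\gamma_i(t)=\sqrt{dn}\,R(t/n)Q(i/d)$.

\begin{theo}\label{locallaw}
Assume that $(\log n)^A\le d\le n/(\log n)^A$. Conditional on $\{T_W>n\}$,
$$\frac{S_i(t)-\gamma_i(t)}{\sqrt{dn}}\to0\quad\mbox{and}\quad\frac{S_i(t)-S_j(t)}{\gamma_i(t)-\gamma_j(t)}\to1$$
in probability, simultaneously for all $t,i,j$ such that $t/n$, $i/d$, $j/d$ lie in a given compact subset of $(0,1)$ and $j-i\ge(\log n)^5$.
\end{theo}

For general steps, the earlier results we know of require $d$ to be much smaller. Baik and Suidan~\cite{BS} obtained edge and bulk limits for bridges whose length is superexponential in $d$. Denisov, FitzGerald and Wachtel~\cite{DFW} treat continuous-time walks conditioned to stay ordered forever, with a class of steps that may be unbounded. At time $n$ and for $d=n^a$, they prove the semicircle law when $a<1/16$ and the edge limit when $a<3/50$. They note that their exponents are not optimal and that their method could also be applied to the sine process. Both papers approximate the entire system by Brownian motions. Much more is known for two-valued steps, where the model is determinantal; see Gorin and Petrov~\cite{GP} and Aggarwal~\cite{Agg}.

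We follow the general plan of~\cite{Agg}: first a local law by induction on scales, then a sandwich between two solvable dynamics. That plan relies on exact formulas and on monotonicity with respect to boundary data, and a general $\mu$ offers neither. Our main new ingredient is an approximate exchange of paths (Proposition~\ref{exchange}), which yields a comparison principle for every $\mu$. Other borrowed ideas are credited where they are used.

\subsection{Examples}
The event $\{T_W>n\}$ is unchanged when the same increasing affine map is applied to all steps. The assumptions on the mean and the variance are therefore only a normalization.

\begin{exem}
Let $\mathfrak S\subset\ZZ$ be any finite set with at least two elements. Choose uniformly a family of $d$ paths of length $n$, with steps in $\mathfrak S$, that start from $-1,\ldots,-d$ and remain strictly ordered. After adding $i$ to the $i$-th path and normalizing, Theorem~\ref{mainthm} applies. For $\mathfrak S=\{0,1,3\}$, say, two paths can cross without meeting, so the Karlin--McGregor formula fails, and the step distribution is not log-concave. Still, the probability that no path lies in $[z,z+x/\nu]$ at time $sn$ converges to the Fredholm determinant of the sine kernel on $[0,x]$.
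\end{exem}

\subsection{Degenerate cases}
The conclusion of Theorem~\ref{mainthm} is false, for every $\mu$, as soon as $d/n$ does not tend to $0$. Indeed, $\Xi_n(0)$ is carried by a deterministic progression with difference $\nu h$. If this difference stays away from $0$, then along a subsequence some fixed open interval contains no point, whereas $\Xi(0)$ has intensity $1$.

We do not settle the remaining window $n/(\log n)^A<d=o(n)$, and we make no attempt to optimize $A$; the proof works with $A=10^9$. Nor do we treat unbounded or non-lattice steps.

Section~\ref{prep} gathers the tools, and Section~\ref{proofs} contains the proofs of both theorems.

\section{Preparatory material}\label{prep}

The letters $c,C$ denote positive constants that may depend on $\mu$ and on parameters declared fixed. All estimates are meant for $n$ large enough.

\subsection{More on ordered Brownian motions}
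By \emph{ordered Brownian bridges} we mean independent standard bridges conditioned to stay ordered, and possibly between a ceiling and a floor. The endpoints, the ceiling and the floor form the \emph{boundary data}. We use three known facts.

\smallskip
(B1) If the boundary data are raised, the two families of ordered bridges can be coupled so that every path is raised (\cite{CH}, Lemmas 2.6 and 2.7). The same holds, with the same proof, when the final points are free.

(B2) Let $\Gamma$ be a Hermitian Brownian motion with $\EE|\Gamma_{ij}(s)|^2=s$, and let $D$ be diagonal with distinct entries $x_j$. The eigenvalues of $D+\Gamma(s)$ form a determinantal process (\cite{KT10}, Proposition 2.1). Its kernel between $(s,x)$ and $(t,y)$ is
\begin{equation}\label{KT}
\sum_jp_s(x-x_j)\int_\RR p_t(w)\prod_{k\ne j}\frac{y+\ii w-x_k}{x_j-x_k}\,dw-\mathbf 1_{s>t}\,p_{s-t}(x-y).
\end{equation}
With $\alpha=1-s/T$, the eigenvalues of $\alpha(D+\Gamma(s/\alpha))$ are ordered Brownian bridges from $(x_j)$ to $0$ on $[0,T]$.

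(B3) Scale a GUE matrix of size $N$ so that its semicircle density at $0$ is $1$. With probability at least $1-N^{-10}$, each eigenvalue is within $N^{1/2}$ of the corresponding quantile. This is a weak form of the main theorem of~\cite{EYY}.

\smallskip
The next lemma is the source of the constant $\pi^2$ in what follows.

\begin{lemm}\label{brown}
Fix $B\ge1$ and put $c_1=1/(10B)$. Let $m$ be large, $m^4\le\tau\le2m^4$ and $1/B\le g\le2Bm^{1/3}$. Let $b_1,\ldots,b_m$ be independent Brownian motions.
\begin{enumerate}
\item[(a)] For all starting points,
$$\EE\Big[\exp\Big(-\frac{\pi^2}{3g^3}\int_0^\tau(b_1-b_m)\Big);\ b_1>\cdots>b_m\mbox{ on }[0,\tau]\Big]\le e^{-\tau(m\pi^2/(2g^2)-C)}.$$
\item[(b)] Suppose that $|b_i(0)+ig|\le c_1$ for all $i$. With probability at least $e^{-\tau(m\pi^2/(6g^2)+C)}$, the points $-g+2c_1,b_1,\ldots,b_m,-mg-2c_1$ stay in decreasing order and $1/m$ apart on $[0,\tau]$, and $|b_i(\tau)+ig|\le c_1/2$ for all $i$.
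\end{enumerate}
\end{lemm}

\begin{proof}
On the simplex of $k$ ordered points in $[0,L]$, the lowest Dirichlet eigenvalue of $-\frac12\Delta$ is $\pi^2(1^2+\cdots+k^2)/(2L^2)$. Its normalized eigenfunction is $\det(\sqrt{2/L}\sin(\pi jx_i/L))$, up to sign.

(a) Freeze $x_1$ and $x_m$, and apply this with $k=m-2$ and $L=x_1-x_m$. For every $L>0$ we have
$$\frac{\pi^2k^3}{6L^2}+\frac{\pi^2L}{3g^3}\ge\frac{k\pi^2}{2g^2}.$$
So the killed Feynman--Kac semigroup has $L^2$ norm at most $e^{-t(m-2)\pi^2/(2g^2)}$ at time $t$. Its kernel at time $1$ has $L^2$ norm at most $1$ in the final variable. The indicator of the cube of half-side $m^5$ around the starting point has norm $(2m^5)^{m/2}\le e^\tau$. The probability of ending outside this cube is at most $2me^{-m^6/4}$. These bounds give (a).

(b) Let $\Sigma_j$ be the simplex on which the $m+1$ spacings exceed $j/m$. Between any two points of $\Sigma_2$, the density at time $1$ of the motion killed outside $\Sigma_1$ is at least $e^{-Cm^4}$: it suffices that each coordinate of the bridge stays within $1/(2m)$ of a segment. The lowest eigenvalue of $\Sigma_2$ is $E=m\pi^2/(6g^2)+O(1)$, and its eigenfunction is bounded by $m!$. Hence
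$$\int_{\Sigma_2}\PP_x(b\mbox{ stays in }\Sigma_2\mbox{ until }\tau-2)\,dx\ge(m!)^{-2}e^{-\tau E}.$$
Use the density bound for the first and last units of time. The final cube lies in $\Sigma_2$ and has volume $c_1^m$.
\end{proof}

\subsection{More on the random walk}
Put $\rho=\sqrt{d/n}$. From now on we use \emph{reduced units}: a path takes steps with law $\rho\xi$, where $\xi\sim\mu$, at the times of $\rho^2\ZZ$. We write $\PP(y)$ for the probability that independent walks take the steps of a family of paths $y$. Let $X_i(t)$, $0\le t\le d$, have the law of $\rho S_i(t/\rho^2)$ conditional on $\{T_W>n\}$. Its \emph{gaps} $X_i-X_{i+1}$ should be of order $1$.

A \emph{site} is a pair $(i,t)$ with $1\le i\le d$ and $t\in\rho^2\ZZ\cap[0,d]$. Its neighbours are the sites among $(i\pm1,t)$ and $(i,t\pm\rho^2)$. A \emph{box of side $K$} is the set of sites with $i_0<i\le i_0+K$ and $t_0\le t\le t_0+K$. We give it the coordinates
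$$(s,u)=\big((t-t_0)/K,(i-i_0)/K\big)\in[0,1]^2.$$
Durations are rounded to multiples of $\rho^2$ without comment. Boxes always have side $K\ge(\log n)^5$, and come with the parameters
$$m=\lfloor\min(K,1/\rho)^{1/100}\rfloor,\qquad\delta=m^{-1/7},\qquad r\in\rho h\ZZ\cap[m^{-2}/2,m^{-2}].$$
For each path of a family $y$ in the box, take the largest number of non-overlapping time intervals over which its increment is at least $r/4$ in absolute value. Let $\N(y)$ be the sum of these numbers.

Finally, an ordered family is \emph{$K$-regular} if its paths satisfy
\begin{equation}\label{modulus}
|y_i(t)-y_i(t')|\le K^2|t-t'|^{1/2}
\end{equation}
and every time interval of length $K^{-5}$ contains a time of $\rho^2\ZZ$ at which all gaps are at least $K^{-9}$.

\begin{lemm}\label{crude}
\begin{enumerate}
\item[(a)] $\PP(T_W>n)\ge e^{-Cd^2\log n}$.
\item[(b)] For independent walks in a box of side $K$, $\PP(\N>K^{9/4})\le e^{-cK^{9/4}}$.
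\item[(c)] Let $\log n\le K\le\rho^{-1/500}$, and consider at most $3K$ paths of duration at most $3K$. There is a set $\A$ of arrays of steps, with $\PP(\A)\le e^{-cK^3}$, such that every ordered family whose steps are not in $\A$ is $K$-regular.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) We use the original units. Let walk $i$ take the largest step $(d-i)k$ times, and then the smallest step until time $dk$. This creates gaps larger than any given constant, at a cost $e^{-Cd^2}$.

Suppose now that the gaps are at least $g$, with $g$ large. During $dg^2$ steps, ask walk $i$ to stay within $g/4$ of the line of slope $2(d-i)/(dg)$ issued from its position. This has probability at least $e^{-Cd}$, by Donsker's theorem on $d$ successive blocks of $g^2$ steps. The walks then stay ordered, and their final gaps are at least $2g$. At most $C\log n$ such stages are needed.

(b) Cut each path at the successive times at which its oscillation reaches $r/4$. Given the past, a piece lasts at least $cr^2$ with probability at least $1/2$. There is room for only $CK^2m^4=o(K^{9/4})$ such long pieces, and Hoeffding's inequality concludes.

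(c) By Hoeffding's inequality, \eqref{modulus} fails with probability at most $e^{-cK^4}$. Take a time grid of mesh $K^{-9}$ and split it into groups of $3K+1$ consecutive times. Call a group suspect if some gap changes by less than $K^{-9}$ between two of its times. These events depend only on the steps and are independent. By the Berry--Esseen theorem, each has probability at most $CK^3K^{-9/2}\le1/2$. By the pigeonhole principle, a group that is not suspect contains a time at which all gaps are at least $K^{-9}$. Every interval of length $K^{-5}$ contains at least $K^3/5$ consecutive groups, and a union bound concludes.
\end{proof}

\section{Proofs of results}\label{proofs}

In Section~\ref{barriers} we construct families of paths that follow a prescribed profile. In Section~\ref{exch} we show that they act as barriers for $X$. Section~\ref{flat} deduces that $X$ is nearly affine in all small boxes, and Section~\ref{relax} finds the sine process inside such a box. In Sections~\ref{barriers} to~\ref{flat} we assume that $(\log n)^A\le d\le n/(\log n)^A$.

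\subsection{Barriers}\label{barriers}
Fix $B\ge10$. A \emph{profile} is a function $\psi(s,u)$ on $[0,1]^2$ for which $g=-\psi_u$ and the \emph{pressure} $\Pi=\pi^2/(3g^3)$ satisfy
$$|\psi_s|,\ |\psi_{ss}|,\ |\partial_s\log g|,\ |\nabla\Pi|\le B,\qquad 1/B\le g\le B(u(1-u))^{-1/3}.$$
We put
$$\M\psi=\psi_{ss}+\Pi_u=\psi_{ss}+\pi^2\psi_u^{-4}\psi_{uu}.$$
The equation $\M\psi=0$ is Matytsin's equation~\cite{Mat} for the limit shape of ordered Brownian motions, in the form used in~\cite{AH}.

Take a box of side $K$, and let $\Psi$ be $K\psi$ plus a constant, viewed as a function of the site. We consider families $y$ of $K$ paths in the box, with free final points. Their starting points are the initial values of $\Psi$, rounded to the lattice on which $X$ lives at that time.

Choose $k_0$ such that every multiple of $h$, of absolute value at most the diameter of the support of $\mu$, is a sum of at most $k_0$ differences of points of the support. A \emph{window} is a stretch of $\lceil\rho^{-1/2}\rceil$ consecutive steps. A path is \emph{rich} if every window contains each possible step at least $k_0$ times.

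Let $\Y$ be the set of families of rich paths such that
$$|y-\Psi|\le\delta K/2,\qquad y_i-y_{i+1}\ge1/(2m),\qquad\N(y)\le K^{9/4}.$$
Let $\Y^+$ be the larger set of families with $y_i-y_{i+1}\ge-3r$. Define
\begin{gather*}
V(y)=\rho^2\sum\Pi\cdot(y_i(t)-y_{i+1}(t)),\\
w(y)=\mathrm{const}\cdot\PP(y)\exp\Big(\sum\psi_s\cdot(y_i(t)-y_i(t-\rho^2))-V(y)\Big).
\end{gather*}
The sums run over the sites $(i,t)$ after the initial time, the last line being omitted in $V$, and $\psi_s,\Pi$ are evaluated at the site. The constant is chosen so that $w(\Y)=1$.

Summation by parts shows that $w(y)$ is proportional to $\PP(y)\exp(\sum Fy)$ for a \emph{force} $F$ on the sites. If $\psi_{ss}$ and $\Pi_u$ are $2/3$-H\"older, as they will be, then
\begin{equation}\label{force}
F=-\frac{\rho^2}K\big(\M\psi+O(K^{-2/3})\big),\qquad\mbox{resp.}\qquad F=\psi_s+O(\rho^2),
\end{equation}
before, resp.\ at, the final time. On the first and last lines this holds provided that $\Pi$ vanishes at $u=0$ and $u=1$.

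\begin{prop}\label{barrier}
\begin{enumerate}
\item[(a)] For every set $\A$ of families, $w(\A\cap\Y^+)\le e^{CK^2}\PP(\A)^{1/2}$.
\item[(b)] The families of $\Y^+$ that exceed $\Psi+\delta K/2$ at some site with $1/B\le u\le1-1/B$ have total weight at most $\exp(-K^2m^{-1/2})$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\tilde\PP$ be the law obtained from $\PP$ by the exponential tilt $\psi_s$. The steps remain independent, and $w=e^{-V}\tilde\PP/Z$ with $Z=\tilde\EE[e^{-V};\Y]$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\tilde\PP(\A)\le e^{CK^2}\PP(\A)^{1/2}.
\end{equation}
The mean of a step with bounded tilt $\lambda$ has derivative $\rho^2(1+O(\rho))$ in $\lambda$. Hence $\bar y=\tilde\EE y$ equals $\Psi+O(\rho K)$. Since $|\partial_s\log g|\le B$, the gaps of $\bar y$ are those of $\Psi$ multiplied by $1+O(\rho)$. Put $\zeta=y-\bar y$ and $E=\iint\pi^2/(2g^2)\,ds\,du$.

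\smallskip
\emph{Cells.} Cut time into periods of length $\tau\in[m^4,2m^4]$. Collect the lines with $1/m\le u\le1-1/m$ into groups of $m$ consecutive lines. This leaves $O(K/m)$ exceptional lines. A \emph{cell} is a group during a period. In a cell, $\Pi$ and $g$ are constant up to $O(m^{-90})$, and the gaps of $\bar y$ equal $g+O(m^{-90})$.

Outside an event of probability $e^{-m^{20}}$, the increments of the $\zeta_i$ in a cell can be coupled within $m^{-10}$ with independent standard Brownian motions. To see this, use the Skorokhod embedding. The stopping times, divided by $\rho^2$, have mean $1+O(\rho)$ and a bounded exponential moment. So the clock errs by more than $\rho^{1/2}$ with probability at most $\exp(-\rho^{-9/10})$. The Brownian modulus of continuity and $\rho\le m^{-100}$ give the claim. With a failure probability of the same order, every half-window of the period contains each step $k_0$ times.

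\smallskip
\emph{Lower bound on $Z$.} Let $c_1=1/(10B)$. In each cell we require that:
\begin{itemize}
\item the gaps within the group are at least $1/(2m)$;
\item $\zeta\le3c_1$ on its first line and $\zeta\ge-3c_1$ on its last line;
\item $|\zeta|\le c_1$ at the end of the period.
\end{itemize}
On exceptional lines we require $|\zeta|\le2c_1$, and $|\zeta|\le c_1$ at the end of each period. On all lines we also require the property of half-windows.

Given that the earlier periods succeeded, a cell succeeds with probability at least $e^{-\tau(m\pi^2/(6g^2)+C)}$. This is Lemma~\ref{brown}(b), applied to the approximations of $\zeta_i-ig$, where the lines of the group are numbered from $1$ to $m$. An exceptional line succeeds with probability at least $e^{-C\tau}$. So the whole event has probability at least $\exp(-K^2(E/3+C/m))$. By \eqref{CS} and Lemma~\ref{crude}(b), we may add the condition $\N\le K^{9/4}$. The event is then contained in $\Y$, and $|\zeta|\le m^2$ on it.

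The exceptional gaps of $\bar y$ add up to $O(Km^{-2/3})$, so that $V(\bar y)\le K^2(2E/3+Cm^{-2/3})$. Summation by parts in $i$ gives $V(y)-V(\bar y)=O(Km^2)$ on our event. Therefore
\begin{equation}\label{lower}
Z\ge\exp\big(-K^2(E+Cm^{-2/3})\big).
\end{equation}
Since $V\ge-CrK^2$ on $\Y^+$, part (a) follows from \eqref{CS}.

\smallskip
\emph{Upper bound.} Let $\eta=m^{-1/6}$. A \emph{band} is a union of consecutive groups with between $\eta K$ and $2\eta K$ lines. Fix a band and a time $t$. Let $\PP'$ be obtained from $\tilde\PP$ by adding $\eta$ to the tilt of the steps of the band up to time $t$. Within a cell, this adds the same drift to all paths, up to a total error $O(\rho m^4)$.

On $\Y^+$, add $3r$ to every gap in $V$, which changes $V$ by $O(rK^2)$. All terms are now non-negative. Keep only the terms and the constraints that are internal to cells, and replace $\Pi$ by its minimum on each cell. The groups become independent. In a cell, lower the $i$-th path by $4ri$ and remove the common drift. The Brownian approximations of the resulting paths are ordered, and $b_1-b_m$ exceeds the sum of the enlarged gaps by at most $Cmr$. By Lemma~\ref{brown}(a), the cell contributes at most $e^{-\tau(m\pi^2/(2g^2)-C)}$, whatever its starting points. By the Markov property,
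\begin{equation}\label{upper}
\EE'[e^{-V};\Y^+]\le\exp\big(-K^2(E-C/m)\big).
\end{equation}
As $m^{-2/3}=\eta^4$, \eqref{lower} and \eqref{upper} give
$$\sum_{y\in\Y^+}w(y)\exp\Big(\eta\sum_{i\in\mathrm{band}}\zeta_i(t)\Big)\le e^{C\eta^3K^2}.$$

Now let $y\in\Y^+$ exceed $\Psi+\delta K/2$ at a site $(i,t)$ as in (b). Since $\eta=o(\delta)$, we have $\zeta_j(t)\ge\delta K/4$ throughout a band just above line $i$. Markov's inequality bounds the weight of this event by $e^{-\delta\eta^2K^2/5}$. A union bound over bands and times proves (b), because $\eta^3=m^{-1/2}$.
\end{proof}

\subsection{Exchange of paths and comparison}\label{exch}
Keep the box and the profile. Let $\Omega$ be a set of sites of the box, none of them at its initial time, all of whose neighbours belong to the box. Assume that $\sum_\Omega|F|\le CK$. We condition on the values of $X$ outside $\Omega$, and $\Psi$ may depend on these values. Let $\U=\U(X)$ be the union of those connected components of $\{X>\Psi-\delta K\}$, in the box, that are contained in $\Omega$.

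\begin{prop}\label{exchange}
\begin{enumerate}
\item[(a)] Suppose that $F\ge0$ on $\Omega$. The probability that $\N(X)\le K^{9/4}$ and that $X>\Psi+\delta K$ at some site of $\U$ with $1/B\le u\le1-1/B$ is at most $\exp(-K^{3/2})$.
\item[(b)] Let $\mathcal R$ be a rectangle of sites of the box and $\A$ a set of arrays of steps in $\mathcal R$. Consider the event that $\N(X)\le K^{9/4}$, $|X-\Psi|\le K$ on the box, $\mathcal R\subset\U$, $X>\Psi+\delta K$ on $\mathcal R$, and the steps of $X$ in $\mathcal R$ belong to $\A$. Its probability is at most $e^{CK^2}\PP(\A)^{1/2}$.
\end{enumerate}
\end{prop}

The idea is to replace $X$ and a barrier by their minimum and their maximum on $\U$, as in classical path switching and in Sheffield's cluster swapping~\cite{She}. Our paths jump over each other, so each crossing has to be repaired. There are few crossings, and all the repairs can be made on the barrier.

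\begin{proof}
Let $x$ be a possible value of $X$ with $\N(x)\le K^{9/4}$, and let $y\in\Y$. For different integers $k$, the upcrossings of $kr+[r/4,3r/4]$ by $x_i-y_i$ take place on disjoint time intervals. On each of them $x_i$ or $y_i$ moves by at least $r/4$. So for some $0\le k<K$ there are at most $2K^{5/4}$ such upcrossings on all lines together. We replace $y$ by $y+kr$, and subtract $kr$ again at the end. Note that $kr=o(\delta K)$.

\smallskip
\emph{The exchange.} Scan each line $i$ from left to right. We modify $y_i$ along the way, and $D$ denotes $x_i-y_i$ for the current $y_i$. Let $\sigma_1$ be the next time at which the site is in $\U$ and $D\ge r$. Let $\sigma_0$ be the last time before $\sigma_1$ with $D\le0$; it exists because $\U$ avoids the initial time. Let $\sigma_2$ be the first time after $\sigma_1$ with $D\le D(\sigma_0)$. Then $D(\sigma_0)-D(\sigma_2)=\rho j$, where $j$ is a multiple of $h$ between $0$ and the diameter of the support.

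Since $y_i$ is rich, we can lower $y_i(\sigma_2)$ by exactly $\rho j$ by changing at most $k_0$ steps in the two windows before $\sigma_2$. We make the decreasing changes in the first window and the increasing ones in the second, so that $y_i$ is nowhere raised. We then return to the former path by changing at most $k_0$ steps in the window after $\sigma_2$. Now
$$-C\rho\le D(\sigma_0)=D(\sigma_2)\le0,\qquad D\ge D(\sigma_0)\quad\mbox{on }[\sigma_0,\sigma_2].$$
Resume the scan at $\sigma_2$.

During a window, $D$ varies by $O(\rho^{1/2})=o(r)$. Hence the windows used are disjoint, each comes after the corresponding $\sigma_1$, and $y_i$ is moved by at most $C\rho$. All the sites involved satisfy $x>y-r>\Psi-\delta K$ and are joined to $(i,\sigma_1)$ along the line, so they lie in $\U$. In particular, $\sigma_2$ and the following window exist unless we reach the final time $d$ of the walk. If $\sigma_2$ is missing, we let the interval run to the end and change no step. If only the last window is missing, we omit the return.

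Finally, exchange the steps of $x_i$ and of the modified $y_i$ on each interval $[\sigma_0,\sigma_2]$. Call the resulting families $x'$ and $y'$. They agree with $x$ and $y$ outside $\U$. On $\U$ we have
\begin{gather*}
\min(x,y-C\rho)\le x'\le\min(x,y+2r),\\
|y'-\max(x,y)|\le r+C\rho,\qquad y'\ge y-C\rho.
\end{gather*}

\emph{The order is preserved.} At a neighbour of $\U$ that is not in $\U$ we have $x<y$. If $x'_i(t)=x_i(t)$, then $x'_{i+1}(t)\le x_{i+1}(t)\le x'_i(t)$. Otherwise $(i,t)\in\U$, and
$$x'_{i+1}(t)\le y_{i+1}(t)+2r<y_i(t)-C\rho\le x'_i(t).$$
So $x'$ is a possible value of $X$. Next, the function equal to $\max(x,y)$ on $\U$ and to $y$ elsewhere is ordered, because it equals $\max(x,y)$ at the neighbours of $\U$ too. So $y'\in\Y^+$.

\smallskip
\emph{Counting.} Each interval contains one of the upcrossings counted above. The pair $(x,y)$ can be recovered from $(x',y')$, the integer $k$, and the list of intervals and changed steps. Each changed step alters $\PP(x)\PP(y)$ by a bounded factor. The multiplicity of the map and the change in $\PP(x)\PP(y)$ thus account together for a factor of at most $\exp(CK^{5/4}\log n)\le\exp(K^{3/2})$.

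Let $\mathcal E$ be one of the two events in the statement. Suppose that, for $x\in\mathcal E$ and $y\in\Y$, we have $\sum F(y'-y)\ge-J$ and $y'$ belongs to a set $\mathcal E'$. The conditional law of $X$ is proportional to $\PP(x)$, and $w(\Y)=1$. Summing over pairs, we get
$$\PP(X\in\mathcal E\mid X\mbox{ outside }\Omega)\le\exp(K^{3/2}+J)\,w(\mathcal E'\cap\Y^+).$$
In case (a) we may take $J=C\rho K$, and $y'$ exceeds $\Psi+\delta K/2$ at the site in question. Proposition~\ref{barrier}(b) concludes. In case (b) we may take $J=CK^2$. Each line of $\mathcal R$ lies within one exchanged interval, so $y'$ has the same steps as $x$ in $\mathcal R$. Proposition~\ref{barrier}(a) concludes.
\end{proof}

A first application is the macroscopic shape.

\begin{prop}\label{global}
For every $\eta>0$, with probability tending to $1$,
$$|X_i(t)-d\,R(t/d)Q(i/d)|\le\eta d$$
at all sites with $\eta\le i/d\le1-\eta$.
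\end{prop}

\begin{proof}
Take the whole array as the box, and let $\Omega$ be the set of sites with $t>0$. By Lemma~\ref{crude}(a) and (b), $\N(X)\le d^{9/4}$ with probability tending to $1$. For a fixed small $\kappa>0$, put
$$R_\kappa(s)=\Big(2+\kappa-\frac{4(1-s)^2}{2+\kappa}\Big)^{1/2},\qquad\psi=R_\kappa(s)Q(u)+R_\kappa(0)+\kappa(1+3s-s^2).$$
This is a profile for $B$ large. One computes $R_\kappa''=-4/R_\kappa^3$, $\Pi=8(1-Q^2)^{3/2}/(3\pi R_\kappa^3)$ and $\Pi_u=4Q/R_\kappa^3$. Hence $\M\psi=-2\kappa$ and $\psi_s(1,u)=\kappa$, so $F\ge0$ on $\Omega$ by \eqref{force}.

Take $\Psi=d\psi$. Since $\psi(0,u)\ge\kappa$, every component of $\{X>\Psi-\delta d\}$ is contained in $\Omega$. Proposition~\ref{exchange}(a) gives the upper bound if $\kappa$ is small enough. The lower bound follows by changing the sign of the walks and reversing their labels.
\end{proof}

\subsection{Flatness at small scales}\label{flat}
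For a box of side $K$, let $G$ be the function $(X-X_{i_0+1}(t_0))/K$ of the coordinates $(s,u)$. The box is \emph{$\eps$-flat with slopes $(\beta,b)$} if
$$|G-(\alpha+\beta s-bu)|\le\eps$$
for some $\alpha$. Fix $B_0\ge10$, and call the slopes \emph{moderate} if $|\beta|\le B_0$ and $1/B_0\le b\le B_0$. Let $I=[1/10,9/10]^2$. A polynomial $\Phi(s,u)$ is \emph{admissible} if its coefficients are at most $2B_0$ in absolute value and $-\Phi_u\ge1/(2B_0)$ on $[0,1]^2$.

We say that $G$ has the \emph{comparison property} $(\eps,\Lambda)$ if the following holds for all admissible $\Phi$ of degree at most $\Lambda$. Every site where $G>\Phi+\eps^2$ is joined, by a chain of neighbouring sites on which $G>\Phi$, to a site that is outside $I$ or satisfies $\M\Phi>-\eps^2$. Likewise, every site where $G<\Phi-\eps^2$ is joined within $\{G<\Phi\}$ to a site that is outside $I$ or satisfies $\M\Phi<\eps^2$.

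The next lemma is deterministic. It is an improvement of flatness in the manner of Savin~\cite{Sav}. Compactness comes from a planar crossing argument, as in Serrin's proof of the Harnack inequality~\cite{Ser}.

\begin{lemm}\label{improve}
There are $C_0$, $\eps_0$, $\Lambda\ge2$ and a power $\theta\le1/4$ of $1/2$, depending only on $B_0$, with the following property. Suppose that $\eps,1/K\le\eps_0$, that the box is $\eps$-flat with moderate slopes, and that $G$ has the comparison property $(\eps,\Lambda)$. Then the concentric box of side $\theta K$ is $\theta^{1/2}\eps$-flat, with slopes changed by at most $C_0\eps$.
\end{lemm}

\begin{proof}
Let $\L=\partial_s^2+\pi^2b^{-4}\partial_u^2$. Choose $C_0$ such that, for moderate $b$, every solution of $\L f=0$ with $|f|\le1$ in the interior of $I$ has gradient at most $C_0$ at the center, and is within $C_0\theta^2$ of its tangent plane on the concentric square of side $\theta\le1/4$. Choose $\theta$ with $C_0\theta^2\le\theta^{3/2}/2$.

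If the lemma fails, there are counterexamples $G_k$ with $\eps_k\to0$ and $K_k,\Lambda_k\to\infty$. We may assume that their slopes converge to some $(\beta,b)$. Let $l_k$ be the affine approximation of $G_k$ and put $f_k=(G_k-l_k)/\eps_k$, so that $|f_k|\le1$. It suffices to show that a subsequence of $(f_k)$ converges, locally uniformly inside $I$, to a solution of $\L f=0$.

For a polynomial $\phi$, the polynomial $l_k+\eps_k\phi$ is eventually admissible, and $\M(l_k+\eps_k\phi)=\eps_k(\L\phi+o(1))$. This gives the following statement, together with its mirror image.

\smallskip
$(*)$ If $\L\phi>0$ on a compact set $J\subset I$, then for large $k$ every site of $J$ where $f_k<\phi-\eps_k$ is joined within $\{f_k<\phi\}$ to a site outside $J$.

\smallskip
Let $J\subset I$ be a square with sides parallel to the axes, and let $J'$ be the concentric square of half the size. For each side of $J$ there is a polynomial $\phi$ such that $\L\phi>0$ and $\phi<1/2$ on $J$, $\phi<0$ on the three other sides, and $\phi>2c$ on $J'$. Indeed, take the product of a sine and a hyperbolic sine that solves $\L\phi=0$, vanishes on these three sides and has maximum $1/4$. Subtract a small constant, add a smaller convex quadratic, and truncate the Taylor series. By scaling, $c>0$ does not depend on $J$.

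Let $\omega(J)$ be the upper limit of the oscillation of $f_k$ on $J$. We claim that $\omega(J')\le(1-c)\omega(J)$. Suppose not. After extracting a subsequence and applying a fixed affine map to the values, the minimum and maximum of $f_k$ on $J$ tend to $0$ and $1$, and $J'$ contains a site where $f_k<c$ and a site where $f_k>1-c$. Apply $(*)$ at the first site. The chain cannot leave $J$ through a side where $\phi<0$. So this site is joined within $J\cap\{f_k<1/2\}$ to both the top and the bottom of $J$. In the same way, using $1-\phi$, the second site is joined within $J\cap\{f_k>1/2\}$ to both the left and the right sides. These two crossings must share a site, which is absurd.

The claim makes the $f_k$ asymptotically equicontinuous. So a subsequence converges locally uniformly to a continuous function $f$. By $(*)$ and its mirror image, $f$ obeys the comparison principle on discs with all strict polynomial subsolutions and supersolutions of $\L$. These approximate the solution of the Dirichlet problem from both sides. Hence $\L f=0$.
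\end{proof}

Now fix a compact set $\K\subset(0,1)^2$. Call $(i,t)$ a \emph{bulk site} if $(t/d,i/d)\in\K$. Its \emph{macroscopic slopes} are
$$\beta=R'(t/d)Q(i/d),\qquad b=-R(t/d)Q'(i/d).$$
Choose $B_0$ so large that these would be moderate with $B_0/2$ in place of $B_0$.

\begin{prop}\label{iterate}
For every small $\eps_*>0$ there are a power $K_*\ge cd$ of $1/\theta$ and an event $\mathcal G$, of probability tending to $1$, with the following properties. Consider the boxes centered at bulk sites, with sides $K=\theta^jK_*\ge(\log n)^5$, $j\ge0$, and put
$$\eps(K)=\max\big(\eps_*(K/K_*)^{1/2},\,m^{-1/15}\big).$$
\begin{enumerate}
\item[(a)] On $\mathcal G$, each of these boxes is $\eps(K)$-flat. The slopes are the macroscopic ones for $K=K_*$, and change by at most $C_0\eps(K)$ from side $K$ to side $\theta K$.
\item[(b)] For each of these boxes with $j\ge1$ and each set $\A$ of arrays of steps in it, the probability that $\mathcal G$ holds and the steps of $X$ belong to $\A$ is at most $e^{CK^2}\PP(\A)^{1/2}$.
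\end{enumerate}
\end{prop}

\begin{proof}
Take $K_*/d$ small and of constant order. By Taylor's formula, Proposition~\ref{global} and Lemma~\ref{crude}(a) and (b), with probability tending to $1$ all the boxes of side $K_*$ are $\eps_*$-flat with macroscopic slopes and satisfy $\N(X)\le K_*^{9/4}$. Note that
\begin{equation}\label{sum}
\sum_j\eps(\theta^jK_*)\le2\eps_*+C(\log n)^{-1/300}+C\rho^{1/1500}\log n=2\eps_*+o(1).
\end{equation}
So the slopes will remain moderate throughout the induction.

Consider a box of side $K$, and the event $\mathcal F$ that it is $\eps(K)$-flat with moderate slopes and that $\N(X)\le K^{9/4}$ in it. There is a set of $\delta^{-C}$ polynomial profiles, with a common constant $B$, such that each admissible $\Phi$ of degree at most $\Lambda$ has an approximant $\psi$ in the set with
$$\Phi+2\delta\le\psi\le\Phi+3\delta,\qquad|\M\psi-\M\Phi|\le\delta.$$
Take $\Psi=X_{i_0+1}(t_0)+K\psi$, and let $\Omega$ be the set of sites of $I$ where $\M\psi\le-\delta$. Then $F\ge0$ on $\Omega$. By Proposition~\ref{exchange}(a), on $\mathcal F$ and outside an event of probability $\exp(-K^{3/2})$, every site where $G>\psi+\delta$ is joined within $\{G>\psi-\delta\}$ to a site outside $\Omega$. The same applies to the reflected walk. Since $\delta=o(\eps(K)^2)$, this gives the comparison property $(\eps(K),\Lambda)$, and Lemma~\ref{improve} applies.

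Next, on $\mathcal F$, let $l$ be the affine approximation of $G$. Let $\psi$ be the approximant of
$$\Phi=l+\frac1{2B_0}\Big(\big(s-\tfrac12\big)^2+\big(u-\tfrac12\big)^2-\frac1{10}\Big).$$
If $\eps_*$ is small, then $G<\psi-\delta$ outside $I$, and $G>\psi+\delta$ on the concentric box of side $\theta K$. Apply Proposition~\ref{exchange}(b) with $\Omega=I$, and sum over the possible $\psi$. We get
\begin{equation}\label{domination}
\PP(\mathcal F,\ \mbox{the steps of $X$ in the smaller box are in }\A)\le e^{CK^2}\PP(\A)^{1/2}.
\end{equation}
With Lemma~\ref{crude}(b), this passes the bound on $\N$ to the smaller box.

Thus each step of the induction fails with probability at most $e^{-K}$, and there are at most $n^3$ boxes. Let $\mathcal G$ be the event that the initial step and all later steps succeed. Part (b) is \eqref{domination}.
\end{proof}

\subsection{The sine process in a flat box}\label{relax}
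We first treat Brownian paths. The sandwich is inspired by~\cite{Agg}, and the saddle point analysis follows~\cite{Joh} and~\cite{GP}.

\begin{prop}\label{brownsine}
Let $a=1/2000$, and let $K,\ell\to\infty$ with $\ell\le K^{a/10}$. Let $b_i$, $|i|<K$, be ordered Brownian bridges on $[0,L]$, where $cK\le L\le CK$, with ceiling $b_{-K}$ and floor $b_K$. Suppose that the boundary data satisfy $|b_i(s)+i|\le K^{1-a}$, and that the points $x_i=b_i(0)$ satisfy, uniformly,
\begin{equation}\label{initial}
x_0=o(\ell),\qquad|x_i-x_j+i-j|\le|i-j|^{1-a}+o(\ell).
\end{equation}
Then the point processes formed by the $b_i$ at times $\ell+u_1+o(1),\ldots,\ell+u_k+o(1)$ converge jointly to $\Xi(u_1),\ldots,\Xi(u_k)$.
\end{prop}

\begin{proof}
\emph{A matrix process.} Put $\kappa=a/3$, $M=\lfloor K^{1+\kappa}\rfloor$ and $T=2(2M+1)/\pi^2$. A GUE matrix of size $2M+1$ and variance $T/2$ has semicircle density $1$ at $0$. Its quantiles $\omega_{-M}>\cdots>\omega_M$ satisfy $\omega_{-i}=-\omega_i$ and $\omega_i=-i+O(|i|^3/M^2)$. Extend $(x_i)$ to $|i|\le M$ by keeping $x_i-\omega_i$ constant for $i\ge K$ and for $i\le-K$. Then $|x_i-\omega_i|\le CK^{1-2\kappa}$ for all $i$.

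With $D=\mathrm{diag}(x_i)$ and the notation of (B2), put
$$U(s)=\alpha\Gamma(s/\alpha),\qquad H(s)=\alpha D+U(s),$$
and let $\lambda_{-M}(s)\ge\cdots\ge\lambda_M(s)$ be the eigenvalues of $H(s)$. If $(x_i)$ were replaced by the spectrum of an independent GUE matrix of variance $T/2$, the spectrum of $H(s)$ would be that of a GUE matrix of variance $(T/2)(1-s^2/T^2)$. Apply (B3) at integer times, Weyl's inequality, and the usual bound $C\sqrt{Mt}$ on the norm of an increment of $\Gamma$ over a time $t\ge1$. We find that, with probability $1-o(1/K)$, for all $s\le L$ and $|i|\le K$,
\begin{equation}\label{rigid}
\|U(s)\|^2\le CM(1+s),\qquad|\lambda_i(s)+i|\le CK^{1-2\kappa}.
\end{equation}

\smallskip
\emph{Its local limit.} Let $P(z)=\prod_j(z-x_j)$ and $f(\zeta)=\sum_j(\ell\zeta-x_j)^{-1}$. We claim that $f\to-\ii\pi$ uniformly for $|\mathrm{Re}\,\zeta|\le K^{1/2}$ and $1/2\le\mathrm{Im}\,\zeta\le6$.

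The terms with $|j|>K$ contribute $o(1)$, as one sees by pairing $j$ with $-j$. In the other terms, replace $x_j$ by $x_i+i-j$, where $x_i$ is the point nearest to $\ell\,\mathrm{Re}\,\zeta$. By \eqref{initial}, the error is at most
$$C\sum_{k\in\ZZ}\frac{|k|^{1-a}+o(\ell)}{\ell^2+k^2}=o(1).$$
What remains is $\pi\cot\pi(\ell\zeta-x_i)+o(1)$, which proves the claim. Moreover $|f|\le C\log K$ whenever $\mathrm{Im}\,\zeta\ge1$, because an interval of length $\ell$ contains at most $C\ell$ points.

The function $\Theta(\zeta)=\zeta^2/2+\ell^{-1}\log P(\ell\zeta)$ has derivative $\zeta+f(\zeta)$, so it has a critical point $\zeta_c\to\ii\pi$. On the horizontal line through $\zeta_c$, the two estimates on $f$ and Cauchy's inequality give $|f(\zeta)-f(\zeta_c)|\le|\zeta-\zeta_c|/2$. Hence on this line
$$\mathrm{Re}\,(\Theta(\zeta)-\Theta(\zeta_c))\ge|\zeta-\zeta_c|^2/4.$$
On the vertical line through $\zeta_c$, the derivative of $\mathrm{Re}\,\Theta$ with respect to $\eta=\mathrm{Im}\,\zeta>0$ is
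$$-\eta\Big(1-\ell\sum_j|\ell\zeta-x_j|^{-2}\Big).$$
The bracket increases with $\eta$, vanishes at $\zeta_c$, and converges in $C^1[1,5]$ to $1-\pi/\eta$. Hence $\mathrm{Re}\,(\Theta(\zeta)-\Theta(\zeta_c))\le-c|\zeta-\zeta_c|^2$ on the upper half of this line. The lower half-plane is symmetric.

In \eqref{KT}, put $z=y+\ii w$ and move the line of integration to $\mathrm{Re}\,z=\ell\,\mathrm{Re}\,\zeta_c$. Write the sum over $j$ as a sum of residues in the strip $|\mathrm{Im}\,z'|<\ell\,\mathrm{Im}\,\zeta_c$. The first term of \eqref{KT} becomes
\begin{multline*}
\frac1{2\pi\ii\sqrt{st}}\int_{\ell\overline{\zeta_c}}^{\ell\zeta_c}e^{\frac{(z-y)^2}{2t}-\frac{(z-x)^2}{2s}}dz\\
+\frac1{(2\pi\ii)^2\sqrt{st}}\int dz\oint dz'\,e^{\frac{(z-y)^2}{2t}-\frac{(z'-x)^2}{2s}}\frac{P(z)}{(z-z')P(z')},
\end{multline*}
where $z'$ runs along the boundary of the strip. Let $s-\ell\to u$ and $t-\ell\to u'$, with $x,y$ bounded, and substitute $z=\ell\zeta$, $z'=\ell\zeta'$. The single integral converges to the integral in \eqref{sine}. In the double integral, the integrand is bounded by
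$$C|\zeta-\zeta'|^{-1}\exp\big(\ell\,\mathrm{Re}\,(\Theta(\zeta)-\Theta(\zeta'))+C|\zeta|^2+C|\zeta'|^2\big),$$
so this term is $O(\ell^{-1/2})$. The kernel thus converges locally uniformly to \eqref{sine}. Since $\ell^2/T\to0$, the factor $\alpha$ has no effect in the limit. The conclusion of the proposition therefore holds for $(\lambda_i)$, and the mean number of these points in a bounded interval stays bounded.

\smallskip
\emph{The sandwich.} Put $\eps=K^{-3\kappa/2}$, and let $\lambda^\pm_i$ be the eigenvalues of $H\pm\alpha\eps D^2/K$. They too are ordered bridges. Since $\alpha D=H-U$ and $1/2\le\alpha\le1$, we have the matrix inequalities
$$\tfrac12H^2-2\|U\|^2\le\alpha D^2\le4H^2+4\|U\|^2.$$
On the event \eqref{rigid}, the maps $x\mapsto x\pm C\eps x^2/K$ are increasing on the spectrum of $H$, because $\eps M/K\to0$. Put $Y_i^\pm=\lambda_i^\pm\pm C_1\eps M(1+s)/K$, with $C_1$ large. The min-max principle gives, on this event,
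\begin{equation}\label{sandwich}
\frac{\eps}{2K}\big(\lambda_i^2+M(1+s)\big)\le\pm(Y_i^\pm-\lambda_i)\le\frac{C\eps}K\big(\lambda_i^2+M(1+s)\big).
\end{equation}
For $|i|=K$, and for $s=L$, the left side is at least $c\eps K$, which is much larger than $K^{1-2\kappa}$. For $s=0$ we have $\lambda_i=x_i$. So with probability $1-o(1/K)$, the boundary data of $b$ lie between the corresponding values of $Y^-$ and $Y^+$. Given these values, $Y^\pm$ are ordered bridges inside the rectangle. By (B1), $b$ can be coupled below $Y^+$, and also above $Y^-$, with probability $1-o(1/K)$.

Let $\chi$ be the projection of $\RR$ onto a fixed interval $[-J,J]$, and let $s$ be one of the times of observation. In the coupling with $Y^+$,
$$\EE\sum_{|i|<K}|\chi(Y_i^+(s))-\chi(b_i(s))|\le\EE\sum_{|i|<K}\big(\chi(Y_i^+(s))-\chi(Y_i^-(s))\big)+o(1).$$
As $\eps\ell M/K\to0$, \eqref{sandwich} gives $|Y_i^\pm(s)-\lambda_i(s)|\le o(1)(1+|\lambda_i(s)|)$. So only the indices with $|\lambda_i(s)|\le J+1$ contribute to the right side, each by $o(1)$, and their mean number is bounded. Since $J$ is arbitrary, $b$, $Y^+$ and $\lambda$ have the same local limit.
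\end{proof}

It remains to pass from the walk to Brownian paths, in a rectangle which is very small compared to $1/\rho$.

\begin{lemm}\label{transfer}
Let $\log n\le K\le\rho^{-1/500}$. Consider at most $2K$ walks, conditioned to stay ordered on a time interval of length between $1$ and $2K$, with one of the following kinds of boundary data:
\begin{enumerate}
\item[(i)] starting points only;
\item[(ii)] starting and final points, and a ceiling and a floor that satisfy \eqref{modulus} and whose distance varies by a factor of at most $2$.
\end{enumerate}
Suppose that the prescribed initial and final gaps are at least $K^{-9}$, and that all prescribed values are within $K^2$ of each other. Then the walks can be coupled with ordered Brownian paths having the same data so that their uniform distance tends to $0$ in probability, uniformly in the data.
\end{lemm}

\begin{proof}
Let $Z(\sigma)$ be the probability that unconditioned Brownian paths with the given endpoints keep all gaps above $\sigma$, including those to the ceiling and the floor. We first show that
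\begin{equation}\label{accept}
Z(K^{-10})\ge\exp(-CK^{31}).
\end{equation}
In case (ii), interpolate the ceiling and the floor linearly with mesh $K^{-25}$. This moves them by $o(K^{-10})$ and produces slopes $O(K^{29/2})$. Join the endpoints by convex combinations of the two interpolants, with weights affine in time. The curves obtained stay $K^{-9}/2$ apart. In case (i), take constant curves. By the Cameron--Martin formula, each Brownian path stays within $K^{-10}$ of its curve with probability at least $\exp(-CK^{30})$. This proves \eqref{accept}.

By Pr\'ekopa's theorem that marginals of log-concave functions are log-concave~\cite{Pre}, $\log Z$ is concave. With $\sigma=\rho^{1/5}$, it follows that
\begin{equation}\label{ratio}
0\le\log Z(-2\sigma)-\log Z(2\sigma)\le C\sigma K^{41}\to0.
\end{equation}

Divide time into intervals of length between $\rho^{1/2}$ and $2\rho^{1/2}$. The \emph{skeleton} of a family is the array of its values at the division points, rounded to the lattice in the Brownian case. A family is \emph{tame} if no path oscillates by more than $\rho^{1/4}K^{20}=o(\sigma)$ on any interval. In both models, before conditioning on the order, tameness fails with probability at most $\exp(-K^{35})$. This is negligible compared to \eqref{accept}.

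Richter's local limit theorem~\cite{Ric} states that, at lattice points and for $|x|\le k^{1/6}$,
$$\PP\big(S_1(k)=x\sqrt k\big)=\frac h{\sqrt k}\,p_1(x)\Big(1+O\Big(\frac{1+|x|^3}{\sqrt k}\Big)\Big).$$
Hence a skeleton whose increments are at most $2\rho^{1/4}K^{20}$ has the same unconditioned probability in the two models, up to a factor
$$1+O(K^2\rho^{-1/2}\cdot K^{60}\rho^{3/4})=1+o(1).$$
Let $\mathcal S_\pm$ be the set of such skeletons whose gaps all exceed $\pm\sigma$. A tame family with skeleton in $\mathcal S_+$ is ordered, and a tame ordered family has its skeleton in $\mathcal S_-$. Up to negligible terms, the Brownian probabilities of $\mathcal S_\pm$ lie between $Z(2\sigma)$ and $Z(-2\sigma)$.

By \eqref{ratio}, both conditioned skeletons are therefore within $o(1)$, in total variation, of the Brownian skeleton conditioned on $\mathcal S_+$. Both conditioned families are also tame with probability tending to $1$. Couple them so that their skeletons agree.
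\end{proof}

\subsection{Final steps}

\begin{proof}[Proof of Theorem~\ref{locallaw}]
The first limit is Proposition~\ref{global}, which also gives the second one when $j-i\ge K_*/4$. Otherwise, use the smallest box of Proposition~\ref{iterate} that is centered at $(i,t)$ and contains $(j,t)$. Its side is at most $C(j-i)$. By \eqref{sum}, its slopes are within $C\eps_*$ of the macroscopic ones. Here $C$ does not depend on $\eps_*$, which is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm} when $d\ge(\log n)^A$]
In reduced units we observe $X$ near the time $t=sd$ and the position $\rho z$, where the macroscopic slopes are $(v/\rho,\rho/\nu)$. Put
$$\ell=(\log n)^6,\qquad K=\lceil(\log n)^{130000}\rceil.$$
Then $K^{500}\le\min(d,1/\rho)$. Let $i_*$ be the first label for which $X_{i_*}(t-\ell)$ is nearest to $\rho z-\ell v/\rho$. By Proposition~\ref{global}, $i_*/d\to Q^{-1}(q)$ in probability. We take for $\K$ a compact neighbourhood of $(s,Q^{-1}(q))$.

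By Proposition~\ref{iterate}(b), Lemma~\ref{crude}(c) and a union bound over $i_*$, the lines with $|i-i_*|\le K$ are $K$-regular on $[t-K,t+K]$, with probability tending to $1$. Let $t_-$ be the first time after $t-\ell$, and $t_+$ the last time before $t+K$, at which all their gaps are at least $K^{-9}$. Each value of $(i_*,t_-,t_+)$ defines an event that depends only on $X$ outside the open rectangle
$$\{|i-i_*|<K\}\times(t_-,t_+).$$
Given this triple and the outside values, the paths inside are thus random walk bridges conditioned to stay ordered.

Let $K'$ be the smallest side in Proposition~\ref{iterate} that exceeds $10K$. Let $(\beta,b)$ be the slopes of the box of side $K'$ centered at $(i_*,t)$. By \eqref{sum}, and because $\eps_*$ is arbitrary, they converge in probability to $(v/\rho,\rho/\nu)$.

For sides $k\le K'$ we have $\eps(k)\le Ck^{-1/1500}$. Two boxes of side $K'$ centered in the rectangle overlap on a square of side $K'/2$, so their slopes differ by at most $C\eps(K')$. Summing a geometric series, we see that every box of side $k$ centered in the rectangle or on its boundary has slopes within $Ck^{-1/1500}$ of $(\beta,b)$. Hence, for any two sites of the closed rectangle,
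\begin{multline*}
\big|X_i(t')-X_j(t'')-\beta(t'-t'')+b(i-j)\big|\\
\le C\big(|i-j|+|t'-t''|\big)^{1-1/1500}+C(\log n)^5.
\end{multline*}
The gaps near $i_*$ are $O((\log n)^5)$, so the choice of $i_*$ also gives $X_{i_*}(t_-)=\rho z+\beta(t_--t)+o(\ell)$.

We retain of all this only a property of the boundary data: they satisfy the last two estimates for some $(\beta,b)$ within $o(1)$ of the macroscopic slopes, and the ceiling and the floor satisfy \eqref{modulus}. This property has probability tending to $1$. For such data, Lemma~\ref{transfer} lets us replace the walks by ordered Brownian bridges. Subtract $\rho z+\beta(\cdot-t)$, shift the labels by $i_*$, and divide space by $b$ and time by $b^2$. The hypotheses of Proposition~\ref{brownsine} then hold, with $(t-t_-)/b^2$ in place of $\ell$. On bounded sets, this normalization differs by $o(1)$ from that of $\Xi_n$. The lines outside the rectangle are at distance at least $cK$. The result follows.
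\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm} when $d<(\log n)^A$]
Let $\mathbf M$ be the Brownian meander of $W$ with duration $d$, that is, the limit of ordered Brownian motions as their starting points tend to $0$~\cite{KT02}. We claim that whenever $d\le(\log n)^{2A}$, the values of $X$ and $\mathbf M$ at any $k$ given times can be coupled so that their maximal distance tends to $0$ in probability.

Put $K=\lceil(\log n)^{5A}\rceil$. By Lemma~\ref{crude}(a) and (c), $X$ is $K$-regular with probability tending to $1$. The first time $t_-$ at which all gaps are at least $K^{-9}$ then satisfies $t_-\le K^{-5}$, and $|X_i(t_-)|\le K^{-1/2}$. After $t_-$, Lemma~\ref{transfer} replaces $X$ by ordered Brownian motions. By (B1), these lie stochastically between the two translates by $\pm K^{-1/2}$ of a meander of duration $d-t_-$. Couple them below the upper translate. At any given time, the expected sum of the $d$ distances is at most $2dK^{-1/2}\to0$. Brownian scaling restores the duration $d$, and by \eqref{modulus} this causes an error $o(1)$. The claim is proved.

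Now put $n'=\lfloor\exp(d^{1/A})\rfloor$, so that $(\log n')^A\le d\le(\log n')^{2A}$. The claim applies both to $(d,n)$ and to $(d,n')$, with the same meander. In reduced units, the normalization of $\Xi_n$ depends only on $d$, $s$ and $q$. The theorem has been proved for $(d,n')$, so it holds for $(d,n)$.
\end{proof}

\end{document}
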